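\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\newtheorem*{defi*}{Definition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\lau}[1]{(\!(#1)\!)}

\title{Kato-Kuzumaki's conjecture for function fields over\\ iterated Laurent series over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $k_0$ be a $p$-adic field and $K$ a function field in $m$ variables over the $d$-local field $k_0\lau{t_2}\cdots\lau{t_d}$. We prove that $K$ has the $C_i^q$ property if and only if $i+q\geq d+m+1$. This is the full conjecture of Kato and Kuzumaki for $K$, including its $p$-primary part. More generally, we prove the conjecture for every field obtained from $k_0$ by finitely generated extensions and Laurent series, taken in any order.

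The main tools are a local-global principle for characters of the multiplicative group and a convexity property of valuations attached to families of Witt vectors.
\end{abstract}

\section{Introduction}
For a variety $Z$ over a field $K$, let $\Nm_q(Z/K)$ be the subgroup of the Milnor group $\KK_q(K)$ generated by the norms from the residue fields of the closed points of $Z$. Following Kato and Kuzumaki \cite{KK}, the field $K$ is $C_i^q$ if $\Nm_q(Z/K')=\KK_q(K')$ for every finite extension $K'/K$ and every hypersurface $Z\subseteq\PP^r_{K'}$ of degree $\delta$ with $\delta^i\leq r$. They conjectured that this happens exactly when $i+q\geq\mathrm{cd}(K)$. In characteristic zero, the case $i=0$ follows from the norm-residue isomorphism. The conjecture fails for some very large fields \cite{Mer,CTM}, and the problem is to decide it for the fields of arithmetic geometry.

Izquierdo \cite{Izq} proved it for $\CC(x_1,\dots,x_m)$, and Gambardella and Kartas \cite{GK} for iterated Laurent series over that field. Wittenberg \cite{Wit} showed that $p$-adic fields are $C_1^1$, and $\Q_p\lau{t_2}\cdots\lau{t_d}$ is $C_1^d$ by \cite{GK}. Izquierdo and Lucchini Arteche \cite{ILA} obtained $C_2^2$ for function fields of $p$-adic curves; see also \cite{GS} for transfer results.

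The closest work to ours is Gambardella's \cite{Gam}, on function fields of curves over finite extensions of $\Q_p\lau{t_2}\cdots\lau{t_d}$. These have cohomological dimension $d+2$. He proves that they are $C_{d+1}^{d+1}$, and he lowers the exponent $i$, keeping $q=d+1$, under hypotheses on the points of the curve. We determine all the properties $C_i^q$ of these fields, in any number of variables.

\begin{thmalpha}\label{A}
Let $k_0$ be a $p$-adic field, $d\geq1$, and $K$ a finitely generated extension of $k_0\lau{t_2}\cdots\lau{t_d}$ of transcendence degree $m$. Then $K$ is $C_i^q$ if and only if $i+q\geq d+m+1$.
\end{thmalpha}

\begin{cor*}
The function field of any curve over $k_0\lau{t_2}\cdots\lau{t_d}$ is $C_1^{d+1}$, $C_2^d,\dots,C_{d+1}^1$ and $C_{d+2}^0$.
\end{cor*}

\noindent Theorem \ref{A} is a special case of the following result.

\begin{thmalpha}\label{B}
Let $K_0\subseteq K_1\subseteq\dots\subseteq K_s=K$ be fields such that $K_0$ is $p$-adic and each $K_{j+1}$ is either finitely generated over $K_j$ or equal to $K_j\lau{t}$. Let $n_j$ be the transcendence degree of $K_{j+1}/K_j$ in the first case and $1$ in the second. Then $K$ is $C_i^q$ if and only if $i+q\geq 2+\sum n_j=\mathrm{cd}(K)$.
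\end{thmalpha}

\noindent Higher local fields such as $\Q_p\{\!\{t\}\!\}$, and those of positive characteristic, are not treated here.

The proof is an induction on $q$, one prime $\ell$ at a time, over a larger class of fields. The inductive step says that a non-zero character $K^\times\to\Z/\ell$ remains non-zero on the norms from all finite layers of some algebraic extension of smaller dimension (Theorem \ref{drop}). That extension is found among henselian fields by means of the next result. If $L$ is a function field in one variable over a valued field $(k,v)$ of rank one, a \emph{place} of $L$ is a rank one valuation that either extends $v$ or is trivial on $k$.

\begin{thmalpha}\label{C}
Let $k$ be a perfect henselian field of rank one, $L$ a function field in one variable over $k$, and $M_1,\dots,M_r$ finite separable extensions of $L$. Assume that the henselisation of $L$ at each place contains a copy of some $M_j$. Then $L^\times$ is generated by the norms from the $M_j$.
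\end{thmalpha}

\noindent The case $q=0$ rests on an existence theorem for small values of polynomials over Witt vectors (Proposition \ref{witt}).

Several ideas come from earlier work. Passing to the subfield generated by entries of a symbol appears in \cite{Izq}. Lowering the dimension by extracting roots, combined with the model theory of tame fields, is the method of \cite{GK}, and Lemmas \ref{basicC1} and \ref{transfer} are variants of results proved there. Theorem \ref{C} is in the spirit of patching \cite{HHK,Meh}. Section \ref{sec witt} is inspired by Koll\'ar's work on Ax's conjecture \cite{Kol}, by the description of valuations through contact loci \cite{ELM}, and by the convexity argument of \cite{XZ}. Lemma \ref{untilt} adapts the approximation of polynomials used in the tilting equivalence \cite{Sch}.

\section{Preliminaries and notation}
We fix two primes $p$ and $\ell$, possibly equal. We write $G_K$ for the absolute Galois group of $K$.

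\subsection*{$C_i$ properties at $\ell$}
For a perfect field $K$, let $K^{(\ell)}$ be the fixed field of an $\ell$-Sylow subgroup of $G_K$. We say that $K$ is $C_i$ \emph{at} $\ell$ if $K^{(\ell)}$ is $C_i$. A perfect extension of transcendence degree $m$ is then $C_{i+m}$ at $\ell$, by the Lang--Nagata theorem \cite{Lan,Nag}.

Let $E$ be henselian of rank one and characteristic zero, and $f$ an anisotropic form of degree $\delta$ over $E$. By Moret-Bailly's version of Greenberg's theorem \cite[Corollary 1.2.2]{MB}, there is $\eta>0$ such that
\begin{equation}\label{green}
|f(x)|\geq\eta\,|x|^\delta\quad\text{for all }x\in E^n,\qquad |x|=\max|x_i|.
\end{equation}
Hence anisotropy is an open condition, and $E$ is $C_i$ if and only if its completion is.

\subsection*{Valued fields}
We write $wL$ for the value group and $L_w^h$ for the henselisation of $(L,w)$, and we put $b(L)=\dim_{\FF_\ell}wL/\ell\, wL$. This number does not increase in algebraic extensions. We use the following facts.
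\begin{itemize}
\item[(V1)] Every finite subextension of $L_w^h/L$ lies in a field $L(\alpha)$, where the minimal polynomial of $\alpha$ reduces to $T^n-T^{n-1}$. So it also embeds in $L_{w'}^h$ whenever $w'$ satisfies finitely many inequalities $w'(a_j)>0$ that hold for $w$.
\item[(V2)] The valuations of $L$ extending a given valuation of a subfield form a compact space, for the topology in which the sets $\{w(a)>0\}$ are open and closed.
\item[(V3)] A tame field is existentially closed in a valued extension as soon as its value group and residue field are existentially closed in those of the extension. Two tame fields of equal characteristic with elementarily equivalent value groups and residue fields are elementarily equivalent \cite[Theorem 1.4]{Kuh}. Henselian fields of residue characteristic zero are tame.
\item[(V4)] A valued function field in one variable over a defectless field is defectless if its residue extension is transcendental or its value group has larger rational rank \cite[Theorem 1.1]{KuhS}.
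\end{itemize}

\subsection*{Basic fields}
A perfect field $F$ is \emph{basic} if it has a henselian valuation $w$ of finite rank, possibly trivial, with trivial inertia group and pseudo-algebraically closed (PAC) residue field $\kappa$. Such a field is tame and $wF$ is divisible. Algebraic extensions of basic fields are basic. So is a perfect henselian field of rank one with trivial inertia and basic residue field. We refer to \cite[Chapter 11]{FJ} for PAC fields.
\begin{itemize}
\item[(B1)] The group $G_F=G_\kappa$ is projective. So norms between finite extensions of $F$ are surjective.
\item[(B2)] Let $E$ be henselian with residue field $\lambda$, and assume $G_\lambda$ is projective. A section of $G_E\to G_\lambda$ gives a perfect algebraic extension of $E$ with trivial inertia and residue field $\lambda^{\mathrm{perf}}$.
\item[(B3)] If $w$ is non-trivial, $F$ is existentially closed in every valued extension whose residue field is regular over $\kappa$. This follows from (V3).
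\item[(B4)] If a rank one valuation of $\overline F$ does not restrict to a coarsening of $w$, then $F$ is dense in $\overline F$ for it. Indeed, the henselisation of $F$ is separably closed, by Frey--Prestel if $w$ is trivial and by F.~K.~Schmidt otherwise.
\end{itemize}

\begin{lemma}\label{basicC1}
A basic field is $C_1$ at $\ell$.
\end{lemma}
\begin{proof}
Assume $F=F^{(\ell)}$. A hypersurface of degree $\delta\leq r$ in $\PP^r$ has $\chi(\OO)=1$. So it suffices to show that $\ell$ divides the Euler characteristic of every coherent sheaf on a projective scheme $X$ with $X(F)=\emptyset$. By d\'evissage, as in \cite{Wit}, we may take $X$ integral, and we need only find a projective birational $X'\to X$ with $\ell\mid\chi(X',\OO)$.

If $w$ is trivial, take the normalisation. Its field of constants is a proper extension of $F$, since $F$ is PAC.

Otherwise, by (B3), each extension of $w$ to $F(X)$ admits a function $g$ whose residue is algebraic over $\kappa$ and not in $\kappa$. By (V2), finitely many functions $g_1,\dots,g_s$ suffice. Let $\mathcal X'$ be the closure of their graph in $\PP^r\times(\PP^1)^s$ over the valuation ring. It is flat and projective, hence finitely presented. Every point of its special fibre is the centre of an extension of $w$, so this fibre has no $\kappa$-point. The first case and the constancy of $\chi$ finish the proof.
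\end{proof}

\subsection*{Characters}
A \emph{character} of $K$ is a homomorphism $\phi:K^\times\to\Z/\ell$. For $L/K$ finite, put $\phi_L=\phi\circ\Nm_{L/K}$. We say that $\phi$ \emph{survives} in an algebraic extension if $\phi_L\neq0$ for each of its finite subextensions $L$. When $\phi$ is fixed, we call such an extension \emph{alive}, and the other algebraic extensions \emph{dead}. An extension of a dead field is dead. Factoring a monic $P\in L[T]$ of degree $n$, with $L/K$ finite, shows that
\begin{equation}\label{root}
\phi_L((-1)^nP(0))\neq0\ \Longrightarrow\ \phi_{L(\alpha)}(\alpha)\neq0\text{ for some root $\alpha$ of $P$.}
\end{equation}
Survival is preserved by extensions of degree prime to $\ell$. If $K$ is a function field in one variable over a perfect field, it is also preserved by purely inseparable extensions, whose norms are then bijective.

\begin{lemma}\label{comp}
Let $\phi$ be a character of $K$ whose restriction to a subfield $K_0$ survives in an algebraic extension $L_0/K_0$. Then $\phi$ survives in some compositum $KL_0$.
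\end{lemma}
\begin{proof}
For $L\subseteq L_0$ finite over $K_0$, a norm from $L$ is a product of norms from the residue fields of $K\otimes_{K_0}L$. So one of these residue fields is alive. As $L$ varies, the alive ones form an inverse system of finite non-empty sets.
\end{proof}

\begin{lemma}\label{norms}
Let $\mathcal D$ be a non-empty set of finite separable extensions of an infinite field $E$, such that every non-zero character of $E$ survives in a member of $\mathcal D$. There is $a\geq1$ prime to $\ell$ with the following property. For $u\in E^\times$ and $n$ sufficiently divisible, there is a monic separable $P\in E[T]$ of degree $n$ such that $P(0)=(-1)^nu^a$ and $E[T]/P$ is a product of members of $\mathcal D$.
\end{lemma}
\begin{proof}
The quotient of $E^\times$ by the norms from $\mathcal D$ is $\ell$-divisible and has finite exponent $a$. So $\ell\nmid a$, and $u^a$ is a norm from a product $A$ of members of $\mathcal D$, hence from every power of $A$. The elements of norm $u^a$ are the rational points of a trivial torsor under a torus. They are therefore Zariski dense in it, and one of them generates the algebra.
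\end{proof}

\begin{lemma}\label{local}
Let $E$ be henselian of residue characteristic zero and $\phi$ a non-zero character of $E$.
\begin{enumerate}
\item If $0<b(E)<\infty$, then $\phi$ survives in an algebraic extension $E'$ with $b(E')<b(E)$.
\item If $b(E)=0$, then $\phi$ comes from a character $\overline\phi$ of the residue field. If $\overline\phi$ survives in $\lambda'$, then $\phi$ survives in the unramified extension with residue field $\lambda'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For 1, choose $u_0$ with $\phi(u_0)\neq0$ whose value is not divisible by $\ell$. Adjoin successively a root $u_{j+1}$ of $T^\ell+(-1)^\ell u_j$. Each step is totally ramified of degree $\ell$, and $u_{j+1}$ has norm $u_j$. For 2, note that $1$-units are $\ell$-th powers and that unramified norms commute with reduction.
\end{proof}

\section{A local-global principle for characters}\label{sec LG}
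In this section $(k,v)$ is a perfect henselian field of rank one, with completion $\hat k$.

\begin{proof}[Proof of Theorem \ref{C}]
Put $A=\prod M_j$. Let $X_0,X_1,X_2$ be the Berkovich analytifications over $\hat k$ of the smooth projective curves with rings of rational functions $L$, $A$ and $A\otimes_LA$. We use the basic theory of \cite[Chapter 3]{Ber}, including GAGA and the fact that $X_0$ is compact of topological dimension one. Let $\mathcal F_j$ be the direct image on $X_0$ of the sheaf $\mathcal M^\times$ of invertible meromorphic functions on $X_j$. We claim that
\[
\mathcal F_2\xrightarrow{\ \Nm_1/\Nm_2\ }\mathcal F_1\xrightarrow{\ \Nm\ }\mathcal F_0\to1
\]
is exact, where $\Nm_1,\Nm_2$ are the norms of the two projections.

A point $x\in X_0$ determines a place $\xi$ of $L$. The field $\mathcal M_x$ contains $L_\xi^h$, because $\OO_x$ is a henselian local ring with henselian residue field \cite[Theorems 2.1.5 and 2.3.3]{Ber2}. Hence $A_x:=A\otimes_L\mathcal M_x$ is a product $\mathcal M_x\times A'$, and $\Nm$ is surjective at $x$. If $a\in A_x^\times$ has norm $1$, the element $(a,1)$ of $A_x\otimes A_x=A_x\times(A_x\otimes A')$ has norms $a$ and $1$. This proves the claim.

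The sheaf of divisors on $X_2$ is a direct sum of skyscraper sheaves, so it is acyclic. By GAGA, every line bundle comes from a divisor. Thus $\mathrm H^1(X_2,\mathcal M^\times)=0$, and $\mathrm H^1(X_0,\mathcal F_2)=0$. Since $\mathrm H^2$ vanishes on $X_0$, the quotient $\ker\Nm$ of $\mathcal F_2$ also has trivial $\mathrm H^1$. So $\Nm$ is surjective on global sections, which are rational functions over $\hat k$. Finally, $k$ is existentially closed in $\hat k$, so the norm $A^\times\to L^\times$ is surjective.
\end{proof}

For the rest of the section, $K=k(t)$ and $\phi$ is a non-zero character of $K$.

\begin{cor}\label{localise}
An alive algebraic extension of $K$ has an alive henselisation at some place.
\end{cor}
\begin{proof}
For a finite subextension $L$, consider the points of its analytic curve at which the henselisation is alive. They form a closed set by (V1). If this set were empty, compactness and Theorem \ref{C} would give $\phi_L=0$. A point of the inverse limit of these compact sets gives the place.
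\end{proof}

An \emph{operation} is a rule that assigns to each finite alive $L/K$ a finite alive $L'/L$. Given countably many operations, we can build a tower in which each is applied infinitely often. Its union $L_\infty$ is alive, so it has an alive henselisation $H$. We control $H$ through the choice of the operations.

Call a place $\xi$ of $K$ \emph{removable} if, for every finite $L/K$ and every place $w$ of $L$ above $\xi$, each non-zero character of $L_w^h$ survives in a field that is dead for $\phi$.

\begin{lemma}\label{remove}
Assume that $\overline K$ is dead and that $\xi$ is removable. There is an operation such that all the henselisations of $L'$ above $\xi$ are dead.
\end{lemma}
\begin{proof}
Choose $u$ with $\phi_L(u)\neq0$. For each $w$ above $\xi$, apply Lemma \ref{norms} to the dead finite separable extensions of $L_w^h$. This gives polynomials $P_w$ with a common degree $n$ and a common constant term $(-1)^nu^a$, where $\ell\nmid a$. Approximate them simultaneously by a monic $P\in L[T]$ with this constant term. Conclude by Krasner's lemma and \eqref{root}.
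\end{proof}

\begin{prop}\label{tower}
Assume that $k$ is countable, that $b(k)$ is finite and that $\overline K$ is dead. Assume that the places trivial on $k$ and the residually transcendental extensions of $v$ are removable. There is a countable family of operations such that, whenever they are among those used, the valuation of $H$ extends $v$, its residue extension is algebraic, and $b(H)\leq b(k)$.
\end{prop}
\begin{proof}
A residually transcendental place extends the Gauss valuation of $k(y)$ for some $y\in K$. So the places in the statement form a countable set, and Lemma \ref{remove} excludes them all.

We add one operation for each $h\in K^\times$. Consider the places $w$ extending $v$ with $w(h)\notin\Q\, vk$. The group $\Lambda_w(L)=wL/(wL\cap\Q\, vk)$ is infinite cyclic. If $g\in L^\times$ has non-zero class in it, this class generates a subgroup of index at most $[L:k(g)]$.

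Choose $u$ with $\phi_L(u)\neq0$. Its classes are bounded independently of $w$. So for $j$ large, $g=uh^{\ell j}$ is transcendental with non-zero class for all these $w$. (If there is no such $w$, take $L'=L$.) Let $n>[L:k(g)]$ be a power of $\ell$. By \eqref{root}, some root of $T^n+(-1)^ng$ generates an alive field $L'$. The index of $\Lambda_w(L)$ in $\Lambda_{w'}(L')$ is divisible by $\ell$ for every $w'$ above $w$.

It follows that the value group of $H$ is an extension of an $\ell$-divisible group by a group lying between $vk$ and $\Q\, vk$. Hence $b(H)\leq b(k)$.
\end{proof}

\section{Characters of function fields over basic fields}
\begin{prop}\label{charp}
Let $F$ be a countable basic field of characteristic $p$ and $K$ a function field in one variable over $F$. Every non-zero character $\phi$ of $K$ survives in an algebraic extension that is basic or contains $\overline F$.
\end{prop}

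The transcendental elements generate $K^\times$, so by Lemma \ref{comp} we may take $K=F(z)$. Suppose that all the extensions in the statement are dead. Then $F_1K$ is dead for some finite Galois extension $F_1\neq F$, and $\phi(F^\times)=0$ by (B1). We reach a contradiction by induction on the rank of the valuation of $F$.

\subsection*{Step 1: The trivial valuation}
Here $F$ is PAC. Some irreducible polynomial lies outside $\ker\phi$. After a finite extension of $F$ and a translation, we may assume $\phi(z)\neq0$. Write $\phi(g)=\Phi(\operatorname{div}g)$, where $\Phi$ is a homomorphism on the divisors of $\PP^1$ with $\Phi(\infty)=0$. Then $\Phi(0)\neq0$, and $\Phi$ kills the norms of divisors of $\PP^1_{F_1}$.

Let $\pi:Y\to\PP^1$ be a smooth projective curve with $F(Y)$ dead. We claim that $\Phi\circ\pi$ is constant on $Y(F)$. If $J$ is the Jacobian, the fibres of the norm $\mathrm{Res}_{F_1/F}J\to J$ are geometrically integral, so they have rational points. Hence a difference of two rational points is the sum of a principal divisor and a norm from $Y_{F_1}$. Both are killed by $\Phi\circ\pi_*$.

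For $c=0,\infty$, apply (B2) to $K_c^h$. The resulting field is basic, hence dead. This gives a separable cover $Y_c$, with dead function field and with a rational point above $c$. Let $M$ be a compositum of $\overline F$, $F(Y_0)$ and $F(Y_\infty)$.

There is a separable algebraic PAC extension of $K$ linearly disjoint from $M$. Indeed, let $L/K$ be finite, separable and linearly disjoint from $M$, and let $h(X,T)\in L[X,T]$ be absolutely irreducible and separable in $T$. For general $a,a'\in F$, the polynomial $h(a+a'z,T)$ is separable and irreducible over $LM$ \cite[Corollary 12.2.3 and Proposition 13.2.1]{FJ}. Adjoin a root, and iterate over the countably many $h$.

The perfect closure of this PAC field is basic, hence dead. So there is a dead $F(Y)$ linearly disjoint from $M$. The fields $F(Y)F(Y_c)$ are regular over $F$, so their curves have rational points. The claim now gives $\Phi(0)=\Phi(\infty)$, a contradiction.

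\subsection*{Step 2: Removing places}
Assume that the valuation is non-trivial. Let $v$ be its coarsening of rank one. Its residue field $\kappa$ is basic of smaller rank. We check the hypotheses of Proposition \ref{tower} for $(F,v)$. Let $\psi$ be a non-zero character of $L_w^h$. We may assume that it kills the norms from the unramified extension $F_1L_w^h$, since this field is dead.

If $w$ is trivial on $F$, then $\psi$ kills the units by (B1). So it survives in the totally ramified basic field given by (B2).

If $w$ is residually transcendental, then $wL=vF$, and $\psi$ kills $F^\times$ and the $1$-units. So it comes from a character $\overline\psi$ of the residue field. By induction, $\overline\psi$ survives in a perfect field $\lambda'$ that is basic or contains $\overline\kappa$. In both cases $G_{\lambda'}$ is projective. By (B2), $L_w^h$ has a perfect algebraic extension with trivial inertia and residue field $\lambda'$. It is basic or contains $\overline F$, so it is dead. By (V4), each of its finite layers has the same degree as its residue extension. Norms therefore commute with reduction, and $\psi$ survives.

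We obtain an alive henselian field $H$ with $b(H)=0$ and basic residue field. If $\ell\neq p$, the field $(H^{\mathrm{perf}})^{(\ell)}$ is alive and has trivial inertia. So it is basic, a contradiction.

\subsection*{Step 3: Wild inertia}
Assume $\ell=p$. Let $\nu$ be the minimal polynomial of a generator of $F_1/F$, chosen $v$-integral with irreducible separable reduction. A henselian extension of $(F,v)$ contains $F_1$ as soon as its residue field contains a root of $\overline\nu$.

We add two families of operations. For each finite Galois $M/K$, we pass from $L$ to the fixed field of a $p$-Sylow subgroup of $\mathrm{Gal}(ML/L)$. This makes $G_{L_\infty}$ a pro-$p$ group.

The second family is indexed by $h\in\overline K$. If $h\notin L$, take $L'=L$. Otherwise let $M=L(\alpha)$ with $\alpha^p-\alpha=h$. If $M$ is alive, take $L'=M$. If not, let $\sigma$ generate $\mathrm{Gal}(M/L)$, and let $S$ be the set of valuations $w$ of $M$, of any rank, that extend $v$ and satisfy
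\[
w(\sigma x/x-1)>0\quad(x\in M^\times),\qquad w(\nu(x))\leq0\quad(x\in M).
\]
It is compact by (V2). If it is empty, take $L'=L$. Otherwise we construct an alive $L'$ whose henselisations above $S|_L$ contain $F_1$. Choose $u$ with $\phi_L(u)\neq0$, and put $\varepsilon(g)=g^p/u-1$ for $g\in M$. This never vanishes, since $u\notin L^p$.

For each $w\in S$ there is $g$ with $w(\varepsilon(g))>0$. This is clear if $wL$ is divisible and the residue field is perfect. In the other cases $M/L$ is defectless by (V4), with purely inseparable residue extension. So either the residue field is perfect and $wM=p^{-1}wL$, or $wL$ is divisible and the residue field of $M$ consists of the $p$-th roots of that of $L$. In both cases $g$ exists.

Given $g_1,g_2$, put $y=\varepsilon(g_1)/\varepsilon(g_2)$, $e=\nu(0)/\nu(y)$ and $g=eg_1+(1-e)g_2$. Then
\[
\varepsilon(g)=e^p\varepsilon(g_1)+(1-e)^p\varepsilon(g_2).
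\]
Let $w\in S$. If $w(y)\geq0$, then $w(e)=0$ and $w(1-e)\geq w(y)$. If $w(y)<0$, then $w(e)\geq-w(y)$ and $w(1-e)=0$. In both cases $w(\varepsilon(g))\geq\max_j w(\varepsilon(g_j))$. By compactness, a single $g$ works on all of $S$.

Now $u'=u/\Nm_{M/L}(g)$ is a $1$-unit on $S$, and $\phi_L(u')\neq0$. Apply \eqref{root} to $\nu(T)+\nu(0)(u'-1)$. This polynomial reduces to $\overline\nu$ on $S$, so we obtain the required $L'$.

Suppose that the inertia group of $H$ is non-trivial. It has a complement in the pro-$p$ group $G_H$, so some Artin--Schreier extension of $H$ has non-trivial inertia. By density, this extension is defined by some $h\in L_\infty$. Consider a stage containing $h$ at which its operation is applied. There $M$ is dead, since $M\not\subseteq H$, and the valuation of $H$ induces an element of $S$. So $H$ contains $F_1$, which is absurd. Thus $H^{\mathrm{perf}}$ is basic and alive. This contradiction proves Proposition \ref{charp}.\qed

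\section{Small values of polynomials over Witt vectors}\label{sec witt}
The \emph{digits} of a Witt vector $\sum[a_j]p^j$ over a perfect ring are the elements $a_j$.

\begin{prop}\label{witt}
Let $(F,w)$ be basic of characteristic $p$, with valuation ring $\OO$, and let $\varpi\neq0$ satisfy $w(\varpi)>0$. Let $f_1,\dots,f_r\in W(\OO)[x_1,\dots,x_n]$ have no constant term. Let $1\leq D\leq N$ be integers with $nD^2>rN^2$. There is $x\in W(\OO)^n$ such that
\[
f_a(x)\in(p^N,[\varpi]^N)\ \text{ for all }a,\qquad x_i\notin(p^D,[\varpi]^D)\ \text{ for some }i.
\]
\end{prop}

\subsection*{Step 0: Reducing to polynomial coefficients}
For bounded degrees, the statement is a first order property of $(F,w)$, as it only involves $N$ digits. By (V3) and (B2), we may assume that $F$ is algebraic over $\kappa(s)^h$, with the $s$-adic valuation and residue field $\kappa$. Every finite subextension is again of the form $\kappa(s')^h$. So we may change $s$, approximate the digits of the coefficients, and replace $s$ by $s^{1/p^N}$, to arrange that modulo $p^N$ the coefficients are polynomials in $[s]$ over $W_N(\kappa)$. We may also assume that $w(s)=1$ and that $e=Nw(\varpi)$ is an integer.

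Put $\Omega=\overline\kappa$ and $B=W_N(\Omega)$. Let $\mathcal P$ be the perfection of $\Omega[s,x_{ij}]$, where $1\leq i\leq n$ and $0\leq j<N$. Let $f_{aj}\in\mathcal P$, for $j<N$, be the digits of $f_a$ evaluated at $x_i=\sum_j[x_{ij}]p^j$. We look for $x_{ij}\in\OO$ with
\begin{equation}\label{goal}
w(f_{aj})\geq e\ \text{ for all }a,j,\qquad\min_{i,\ j<D}w(x_{ij})\leq\frac{rNe}{nD}.
\end{equation}
This suffices, since $rNe/(nD)<Dw(\varpi)$.

\subsection*{Step 1: Valuations attached to cylinders}
A \emph{level} is a power $R\geq p^N$ of $p$. Put $t=\sum_{j<N}[t_j]p^j$, where the $t_j$ are indeterminates. For $x\in B[\tau]^n$, define a homomorphism
\[
\mathcal P\to\Omega[t_0,\dots,t_{N-1}]^{\mathrm{perf}},\qquad h\mapsto h_x,
\]
by sending $s$ to $t_0^R$ and $x_{ij}$ to the $j$-th digit of $x_i(t)$. Put $\mu_x(h)=\mathrm{ord}_{t_0}(h_x)/R$. We have $t^R=[t_0]^R$ modulo $p^N$. So the condition $\mu_x(h)\geq\gamma$ depends only on $x$ modulo a power of $\tau$, and it is Zariski closed in the digits of the coefficients.

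Using digits, we view $(B[\tau]/\tau^m)^n$ as an affine space over $\Omega$. A \emph{cylinder} $\Sigma\subseteq B[\tau]^n$ is the preimage of an irreducible closed subset of such a space that contains $0$. Its codimension is that of the subset. Given a level, put $\mu_\Sigma(h)=\min_{x\in\Sigma}\mu_x(h)$. By irreducibility, this is a semivaluation $\mathcal P\to[0,\infty]$. Let $\mathcal V$ be the set of the $\mu_\Sigma$, of all levels $R$, such that
\[
\operatorname{codim}\Sigma\leq rNeR\quad\text{and}\quad\mu_\Sigma(f_{aj})\geq e\ \text{ for all }a,j.
\]
This set is stable under $G_\kappa$. It is also non-empty. Indeed, substituting $\tau^R$ for $[s]$, the congruences $f_a(x)\equiv0\bmod\tau^{eR}$ amount to $rNeR$ equations, and we can take a component through $0$.

Let $\mu_\Sigma\in\mathcal V$ and $\gamma=\min_{i,\,j<D}\mu_\Sigma(x_{ij})$. Setting $t_1=\dots=t_{N-1}=0$ shows that the coordinates of every $x\in\Sigma$ lie in $(p^D,\tau^{\lceil\gamma R\rceil})$. Hence $\operatorname{codim}\Sigma\geq nD\gamma R$. So every element of $\mathcal V$ satisfies the inequalities \eqref{goal}.

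\subsection*{Step 2: Letting cylinders collide}
\begin{lemma}\label{collide}
Let $\Sigma_c$, for $c\in\FF_p$, be cylinders taken at level $R$. There is a cylinder $\Sigma$, taken at level $pR$, such that
\[
\operatorname{codim}\Sigma=\sum_c\operatorname{codim}\Sigma_c,\qquad\mu_\Sigma\geq\frac1p\sum_c\mu_{\Sigma_c}.
\]
\end{lemma}
\begin{proof}
Choose $m$ such that all the $\Sigma_c$ are defined modulo $\tau^m$. For $\epsilon\in\Omega$, put $P_\epsilon=\sigma^p-[\epsilon]^{p-1}\sigma\in B[\sigma]$. If $\epsilon\neq0$, its roots $[c\epsilon]$ have invertible differences, and $\tau=P_\epsilon$ is a formal coordinate at each of them. Expansion at the roots gives an isomorphism
\[
B[\sigma]_{<pm}\xrightarrow{\ \sim\ }\prod_cB[\tau]/\tau^m,
\]
whose matrix is invertible over the Laurent polynomials in $[\epsilon]$. Let $Y$ be the set of pairs $(\epsilon,y)\in\Omega^\times\times B[\sigma]_{<pm}^n$ whose $c$-th expansion lies in the image of $\Sigma_c$ for every $c$. It is irreducible of codimension $\sum\operatorname{codim}\Sigma_c$. Its closure $\overline Y$ contains $(0,0)$. By Krull's theorem, a component through $0$ of the fibre of $\overline Y$ at $\epsilon=0$ has the same codimension in $(B[\sigma]/\sigma^{pm})^n$. Let $\Sigma$ be the cylinder that it defines.

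Fix $h\in\mathcal P$, $z\in B[\sigma]^n$, and non-negative $\gamma_c\in\Z[1/p]$ with $\gamma_c\leq\mu_{\Sigma_c}(h)$. In $h$, substitute $(t_0^p-\epsilon^{p-1}t_0)^R$ for $s$, and the digits of $(y+P_\epsilon^mz)(t)$ for the $x_{ij}$. Call the result $\Theta$.

Let $(\epsilon,y)\in Y$. At $[c\epsilon]$, the polynomial $y+P_\epsilon^mz$ agrees to any prescribed order with $x(P_\epsilon)$ for some $x\in\Sigma_c$. So modulo any prescribed power of $t_0-c\epsilon$, the element $\Theta$ is $h_x$ evaluated at the digits of $P_\epsilon(t)$. The zeroth digit is $t_0^p-\epsilon^{p-1}t_0$. It follows that $\Theta$ is divisible by
\[
\prod_c(t_0-c\epsilon)^{R\gamma_c}.
\]
After raising to a power of $p$, this is divisibility by a monic polynomial in $t_0$, which is a closed condition on $(\epsilon,y)$. It therefore holds on $\overline Y$. At $\epsilon=0$ it says that $\mu_{y+\sigma^{pm}z}(h)\geq\frac1p\sum\gamma_c$ at level $pR$.
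\end{proof}

Using equal cylinders, we can raise the level without decreasing the semivaluation. So for any $\mu,\mu'\in\mathcal V$ there is $\mu''\in\mathcal V$ with
\begin{equation}\label{convex}
\mu''\geq\lambda\mu+(1-\lambda)\mu',\qquad\lambda=1/p.
\end{equation}

\subsection*{Step 3: A Galois-invariant limit}
Put $|h|_\mu=\exp(-\mu(h))\in[0,1]$. Write $\mathcal P$ as an increasing union of non-zero finite-dimensional $G_\kappa$-stable subspaces $V_j$. Let $S_j(\mu)$ be the minimum, over the bases of $V_j$, of the mean of the $|h|_\mu$ along the basis. Put $S=\sum_{j\geq1}2^{-j}S_j$.

Two elements $\mu,\mu'$ define two filtrations of $V_j$. Choose a basis adapted to both. It computes $S_j(\mu)$ and $S_j(\mu')$. By \eqref{convex},
\[
S(\mu'')\leq\lambda S(\mu)+(1-\lambda)S(\mu')-\sum_j2^{-j}\operatorname*{mean}_{h}\Delta(|h|_\mu,|h|_{\mu'}),
\]
where $h$ runs through the chosen basis of $V_j$ and $\Delta(a,a')=\lambda a+(1-\lambda)a'-a^\lambda a'^{1-\lambda}$. On $[0,1]^2$, the function $\Delta$ is continuous and non-negative, and it vanishes only on the diagonal. So if $S(\mu)$ and $S(\mu')$ are close to $\inf_{\mathcal V}S$, the two seminorms are close on the basis of $V_j$. They are then close on all of $V_j$, since each is the maximum over the basis elements that occur.

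Thus all the minimising sequences converge pointwise to a single semivaluation $\mu$. It is $G_\kappa$-invariant, it has $\mu(s)=1$, and it satisfies \eqref{goal}.

\subsection*{Step 4: Conclusion of the argument}
Let $\mathcal K$ be the henselisation of the valued field defined by $\mu$ on $\kappa[s,x_{ij}]^{\mathrm{perf}}$. It contains the perfect closure $F_0$ of $\kappa(s)^h$. By invariance, $G_{\mathcal K}\to G_\kappa$ is surjective.

We claim that $\Omega F_0$ is algebraically closed in $\Omega\mathcal K$. Otherwise some monic separable $Q\in\Omega[s][T]$, irreducible of degree greater than one over $\Omega\lau{s}$, has a root in $\Omega\mathcal K$. Approximate this root by a quotient $h/h'$ of elements of $\mathcal P$, so that $\mu(Q(h/h'))$ is very large. The same then holds for some $\mu_\Sigma$, hence for some $\mu_x$. By Hensel's lemma, $Q$ has a root in $\Omega(t_1,\dots,t_{N-1})\lau{s}^{\mathrm{perf}}$. This is impossible, because $Q$ defines a separable totally ramified extension of $\Omega\lau{s}$.

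Hence $G_{\mathcal K}\to G_{F_0}$ is surjective, and so is $G_{\mathcal KF}\to G_F=G_\kappa$. The residue field of $\mathcal KF$ is therefore regular over $\kappa$. The system \eqref{goal} has an integral solution in $\mathcal KF$, so it has one in $F$ by (B3). This proves Proposition \ref{witt}.\qed

\section{The $C_n^0$ property for admissible fields}
Let $E$ be a henselian field of rank one, of characteristic zero and residue characteristic $p$. Let $\CC$ be the completion of $\overline E$ and $\CC^\flat$ its tilt, which is algebraically closed \cite{Sch}. Let $\sharp:\CC^\flat\to\CC$ be the usual multiplicative map, and let $\theta$ be the ring homomorphism $\sum[a_j]p^j\mapsto\sum a_j^\sharp p^j$ on Witt vectors with integral digits. We have $|a|=|a^\sharp|$ and $|(a+a')^\sharp-a^\sharp-a'^\sharp|\leq|p|\max(|a|,|a'|)$.

\begin{defi*}
The field $E$ is a \emph{core} if it is countable and there is a countable basic subfield $F\subseteq\CC^\flat$, fixed by $G_E$, such that the algebraic closure of $\Q(F^\sharp)$ is dense in $\CC$. Its \emph{weight} is $1$ if $F$ is algebraically closed and $2$ otherwise.

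A field is \emph{admissible of height $0$} if it has finite transcendence degree $m$ over a core. Its weight is $m$ plus that of the core. A field is \emph{admissible of height $h+1$} if it has finite transcendence degree $m$ over a countable henselian field $k$ of rank one, with $b(k)$ finite, whose residue field is admissible of height $h$. Its weight is $m+b(k)$ plus that of the residue field.
\end{defi*}

Weight and height refer to a chosen presentation. A field is \emph{$n$-admissible} if it has a presentation of weight at most $n$. An extension of transcendence degree $m$ of such a field is $(n+m)$-admissible. A countable algebraically closed field of characteristic zero embeds in $\CC_p$, so it is a core of weight $1$.

\subsection*{Step 1: A dichotomy for cores}
\begin{lemma}\label{dich}
Let $E$ be a core such that the absolute value is non-trivial on $F$. Let $\FF$ be the closure of $\overline F$ in $\CC^\flat$, and put $\|\sum[a_j]p^j\|=\max|a_j||p|^j$ on $W(\FF^\circ)$. Then either $E$ is basic, or there is an integer $c\geq1$ with $|\theta(x)|\geq\|x\|^c$ for all $x\in W(\FF^\circ)$.
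\end{lemma}
\begin{proof}
We use three facts from \cite[\S1.4, \S2.2 and Th\'eor\`eme 2.4.1]{FF}.
\begin{itemize}
\item The norm $\|\cdot\|$ is multiplicative.
\item An element with a unit digit is a unit times a product of factors $p-[a]$ with $|a|<1$.
\item For $0<|a|<1$, the ring $W(\FF^\circ)/(p-[a])$ is the valuation ring of an algebraically closed field, and each of its elements is the class of a Teichm\"uller lift.
\end{itemize}
Put $\rho=\inf_{a\in\FF}|p-a^\sharp|$. If $\rho>0$, choose $c$ with $\rho\geq|p|^c$. The inequality holds for units, for Teichm\"uller lifts and for each $p-[a]$. So it holds for elements with finitely many non-zero digits, and then for all elements by continuity.

Assume $\rho=0$, and let $\CC_0$ be the closure of $\FF^\sharp$. By the third fact, every monic polynomial over $\theta(W(\FF^\circ))$ has approximate roots in $\CC_0$, hence a root. The case of degree one shows that $\CC_0$ is a field, and the general case shows that it is algebraically closed. So $\CC_0=\CC$. Thus $G_E$ acts faithfully on $\overline F$, and $\sharp$ identifies the residue fields of $\overline F$ and $\overline E$.

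If $F$ is dense in $\overline F$, then $E$ is algebraically closed. Otherwise, by (B4), the valuation $w$ that makes $F$ basic refines the absolute value. It induces a $G_E$-invariant refinement of the valuation of $\overline E$. The inertia group of this refinement embeds in that of $(F,w)$, so it is trivial. The residue field of $E$ is algebraic over that of $(F,w)$. So $E$ is basic.
\end{proof}

\subsection*{Step 2: Forms over cores}
\begin{prop}\label{core}
A core $E$ of weight $i$ is $C_i$ at $\ell$.
\end{prop}
\begin{proof}
By Lemma \ref{basicC1} we may assume that $E$ is not basic. If $F$ is dense in $\overline F$, we replace it by $\overline F$. Let $E_F$ be the closure of $\Q(F^\sharp)$. By Ax--Sen--Tate, the completion of $E^{(\ell)}$ is the completion of an algebraic extension of $E_F^{(\ell)}$. So it suffices to show that $E_F$ is $C_i$ at $\ell$.

Let $c$ be as in Lemma \ref{dich}, with $c=1$ if the absolute value is trivial on $F$. Suppose that $f$ is an anisotropic form of degree $\delta$ in $n>\delta^i$ variables, over $E_F$ in the first case below and over $E_F^{(\ell)}$ in the second. Substituting copies of $f$ into itself, we may assume $n>(4c\delta)^i$. For each $D$, put $N=4c\delta D$. We find $y$ with
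\begin{equation}\label{small}
|y|\geq|p|^{3cD},\qquad|f(y)|\leq|p|^N.
\end{equation}
For $D$ large, this contradicts \eqref{green}.

\emph{First case: the absolute value is non-trivial on $F$.} Let $\OO$ be $F^\circ$ if $i=1$, and the ring of $w$ if $i=2$. In the latter case $\OO\subseteq F^\circ$ by (B4). After approximating and scaling $f$, we can lift it to a form over $W(\OO)$.

If $i=1$, put $x_a=\sum_{j<D}[x_{aj}]p^j$. Suitable $p$-th powers of the first $N$ digits of $f(x)$ are forms in the $nD>N$ variables $x_{aj}$. They have a common zero with $\max|x_{aj}|=1$. If $i=2$, apply Proposition \ref{witt} with $|p|^2\leq|\varpi|\leq|p|$. In both cases some coordinate satisfies $\|x_a\|\geq|p|^{3D}$, so $y=\theta(x)$ satisfies \eqref{small}.

\emph{Second case: the absolute value is trivial on $F$.} Then $E_F=W(F)[1/p]$. If $i=1$, this field is $C_1$ by \cite{Lan}. Let $i=2$. We may assume that $f$ has coefficients in the ring of integers $\OO'$ of an extension $E'\subseteq E_F^{(\ell)}$ of degree $r$. A basis of $\OO'$ turns $f$ into $r$ forms in $rn$ variables over $W(F)$.

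Apply (B2) to $F\lau{s}$. The resulting field is basic for the composite valuation. Multiply the forms by a Teichm\"uller lift from $F^\times$ so that their first $N$ digits are $w$-integral, and apply Proposition \ref{witt} to their truncations with $\varpi=s$. The first $N$ digits of the solution lie in a finite extension $F\lau{\sigma}$. After replacing $\sigma$ by a $p$-power root, the solution is a power series in $[\sigma]$ over $W_N(F)$. Let $e$ be the order of $s$ in $\sigma$. Truncating, we obtain $y(\sigma)\in\OO'[\sigma]^n$ with
\[
f(y)\in(p^N,\sigma^{eN}),\qquad y\not\equiv0\bmod(p^D,\sigma^{eD+1}).
\]
Choose a large prime $b\neq\ell$ and an integer $a$ prime to $b$ with $1\leq ea/b\leq2$. Substitute $\sigma=p^{a/b}$. The field $E'(p^{1/b})$ embeds in $E_F^{(\ell)}$ over $E'$. In each coordinate of $y$, the non-zero terms have distinct absolute values. Hence \eqref{small} holds.
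\end{proof}

\subsection*{Step 3: Passing to admissible fields}
\begin{lemma}\label{transfer}
Let $k$ be henselian of rank one and characteristic zero, and $C_n$ at $\ell$. Let $E$ be henselian of rank one, with $b=b(E)$ finite and with residue field $\lambda$ of transcendence degree $m$ over $k$. Then $E$ is $C_{n+m+b}$ at $\ell$.
\end{lemma}
\begin{proof}
We may assume $E=E^{(\ell)}$ and $k=k^{(\ell)}$. Let $P$ be the henselisation of $k(s^{\Q})$ for the $s$-adic valuation. We first show that $P$ is $C_n$.

Let $k^*$ be a non-principal ultrapower of $k$ indexed by the positive integers. The elements bounded by an element of $k$ form a henselian valuation ring containing $k$. Choose $\pi\in k$ with $0<|\pi|<1$. Sending $s^a$ to $(\pi^{a\,j!})_j$ embeds $P$ in this valued field. The residue field embeds in $k^*$ over $k$, so $k$ is existentially closed in it. By (V3), $P$ is existentially closed in the $C_n$ field $k^*$. So $P$ is $C_n$.

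The elementary theory of a dense archimedean ordered group is determined by its quotients modulo the primes \cite{RZ}. So by (V3), $E$ is elementarily equivalent to $\lambda(s^\Gamma)^h$, where $\Gamma\simeq\Q\oplus\Z_{(\ell)}^b$ is a subgroup of $\mathbf R$. This field has transcendence degree $m+b$ over $P$.
\end{proof}

Induction on the height now gives the following result.

\begin{thm}\label{C0}
An $n$-admissible field is $C_n$ at $\ell$.\qed
\end{thm}

\section{The $C_i^q$ properties}
Call a presentation \emph{flat} if all the numbers $m$ and $b(k)$ occurring in it are zero.

\begin{thm}\label{drop}
Let $K$ be admissible of weight $n\geq2$ and $\phi$ a non-zero character of $K$.
\begin{enumerate}
\item If the presentation is not flat, $\phi$ survives in an $(n-1)$-admissible algebraic extension.
\item If it is flat, $\phi$ survives in an algebraic extension that is $C_1$ at $\ell$.
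\end{enumerate}
\end{thm}

\subsection*{Step 1: Untilting extensions}
Let $E$ be a core with basic field $F$. Let $L/E$ be an extension with a character $\phi$, and let $u\in L^\times$ satisfy $\phi(-u)\neq0$. Applying \eqref{root} repeatedly, we choose compatible roots $u^{1/R}$, for $R$ a power of $p$, such that
\begin{equation}\label{roots}
\phi_{L_R}(-u^{1/R})\neq0,\qquad L_R=L(u^{1/R}).
\end{equation}
Let $S$ be a $G_L$-stable set of absolute values on $\overline L$ extending that of $E$, compact for pointwise convergence. Write $\CC_\xi$ for the completion at $\xi\in S$. We assume that $u\notin\overline F^{\,\sharp}$ in each $\CC_\xi$.

The roots of $u$ then define an element $z\in\CC_\xi^\flat$ that is transcendental over $F$. The decomposition group $D_\xi$ of $\xi$ over $\bigcup L_R$ acts on $\CC_\xi^\flat$ and fixes $F(z)$. For an algebraic extension $F'$ of $F(z)$ embedded in $\CC_\xi^\flat$, let $L(\xi,F')\subseteq\overline L$ be the fixed field of the subgroup of $D_\xi$ that acts trivially on $F'$.

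\begin{lemma}\label{untilt}
Let $Q\in F(z)[T]$ be monic and separable of degree $n$. For large $R$ there are monic polynomials $P_R\in L_R[T]$ of degree $n$ such that, for every $\xi\in S$:
\begin{enumerate}
\item there is a $D_\xi$-equivariant bijection $\beta\mapsto\beta_R$ from the roots of $Q$ in $\CC_\xi^\flat$ to the roots of $P_R$;
\item $\beta_{R_0}\in L_R(\beta_R)_\xi^h$ whenever $R\geq R_0$, with $R_0$ large independently of $\xi$.
\end{enumerate}
If $Q(0)=\pm z^a$, we can take $P_R(0)=\pm u^{a/R}$ with the same sign.
\end{lemma}
\begin{proof}
All estimates are uniform on $S$ as $R\to\infty$. Let $g=\sum c_jz^j$ be a non-zero polynomial over $F$. Approximate the coefficients of $\sum(c_j^{1/R})^\sharp u^{j/R}$ by elements of $E$. As $|u|$ is bounded, this gives $g_R\in L_R$ with $|g_R-(g^{1/R})^\sharp|\leq|p|^{1/2}$ for large $R$.

At a given $\xi$, we have $|g_R|>|p|^{1/2}$ for some large $R$. This persists near $\xi$, and there $|g|=|g_R|^R$. By compactness, $|g|$ is bounded away from $0$ on $S$, and it is clearly bounded above. So $|g|^{1/R}\to1$. Taking quotients, every $g\in F(z)$ admits $g_R\in L_R$ within $|p|^{1/3}$ of $(g^{1/R})^\sharp$. Apply this to the coefficients of $Q$ to define $P_R$. The prescribed constant term satisfies the same estimate.

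The roots $\beta$ of $Q$ are bounded, and the discriminant keeps their differences away from $0$. So the elements $(\beta^{1/R})^\sharp$ have absolute value at most $1+o(1)$, and their mutual distances are $1+o(1)$. At each of them, $|P_R|\leq|p|^{1/4}$. Hence each lies within $|p|^{1/(4n)}$ of a unique root $\beta_R$ of $P_R$. This gives 1. Finally, $\beta_{R_0}$ is the unique root of $P_{R_0}$ closest to $\beta_R^{R/R_0}$, so 2 follows from Krasner's lemma.
\end{proof}

Let $\mathcal F$ consist of $\overline{F(z)}$ alone if $F$ is algebraically closed. Otherwise let it consist of $\overline F(z)$ and the basic algebraic extensions of $F(z)$. By Tsen's theorem and Proposition \ref{charp}, every non-zero character of $F(z)$ survives in a member of $\mathcal F$.

\begin{prop}\label{tiltop}
Assume that $L(\xi,F')$ is dead for every $\xi\in S$, every $F'\in\mathcal F$ and every $F(z)$-embedding of $F'$ in $\CC_\xi^\flat$. Then there is a finite alive $L'/L$ whose henselisation at each $\xi\in S$ is dead.
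\end{prop}
\begin{proof}
For $F''/F(z)$ finite and separable, let $U(F'')$ be the set of $\xi\in S$ such that $L(\xi,F'')$ is dead for every embedding. It is open, by Lemma \ref{untilt} and (V1). For $F'\in\mathcal F$, the sets $U(F'')$ with $F''\subseteq F'$ form a filtered cover of $S$, because the space of embeddings is profinite. So $U(F'')=S$ for one of them.

Apply Lemma \ref{norms} to the fields $F''$ with $U(F'')=S$. We obtain $Q$ with $(-1)^nQ(0)=(-z)^a$ and $\ell\nmid a$. Fix a large $R_0$. By part 1 of Lemma \ref{untilt} and compactness, there is $R\geq R_0$ such that $L_R(\alpha)_\xi^h$ is dead for every root $\alpha$ of $P_{R_0}$ and every $\xi$. By part 2, the same holds for the roots of $P_R$. By \eqref{roots} and \eqref{root}, one of these roots generates an alive extension of $L_R$.
\end{proof}

\subsection*{Step 2: The rational function field over a core}
Let $E$ be a core of weight $i$ and $K=E(t)$. We show that $\phi$ survives in an $i$-admissible algebraic extension. Suppose that all of them are dead, so that $\overline K$ is dead. The places trivial on $E$ are removable by Lemma \ref{local}.

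For $j\geq1$, let $S_j$ be the set of absolute values on $\overline K$ that extend that of $E$ and satisfy $|t|\leq j$ and $|t-a|\geq1/j$ for all $a\in\overline E$. It is compact. Let $L/K$ be finite and alive, and choose $u\in L$ transcendental over $E$ with $\phi_L(-u)\neq0$. At each $\xi\in S_j$ we have $t\notin\CC$, hence $u\notin\CC$. So Step 1 applies.

If $F'$ is basic, then $L(\xi,F')$ is a core of weight at most $i$ with respect to $F'$, because $F'^\sharp$ contains $F^\sharp$ and $u$. If $F'=\overline F(z)$, then $i=2$ and $L(\xi,F')$ has transcendence degree one over $L(\xi,F')\cap\overline E$, which is a core of weight $1$. All these fields are dead. So Proposition \ref{tiltop} gives an operation that makes the henselisations at $S_j$ dead.

Use these operations and those of Lemma \ref{remove}. The place of the alive henselisation $H$ extends that of $E$ and lies in no $S_j$. So $t$ is a limit of elements of $\overline E$, and $H$ is a core with respect to $F$. This is a contradiction.

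\subsection*{Step 3: Presentations that are not flat}
We prove part 1 of Theorem \ref{drop} by induction on the height. Let $k$ be the top valued field or core of the presentation, and $m$ the transcendence degree of $K/k$.

Assume $m=0$. The height is then positive, and we may replace $k$ by $K$, since we are done if this lowers the weight. If $b(K)>0$, apply part 1 of Lemma \ref{local}. Otherwise apply the induction hypothesis to the residue field, followed by part 2 of that lemma.

Assume $m\geq1$. Choose $t\in K$ transcendental over $k$ with $\phi(t)\neq0$. By Lemma \ref{comp} we may take $K=k(t)$. Height $0$ is Step 2. In positive height, suppose that all $(n-1)$-admissible algebraic extensions are dead. The places trivial on $k$ are removable by Lemma \ref{local}. The residually transcendental ones are removable by the case $m=0$, applied at the same height. Proposition \ref{tower} then gives an alive $(n-1)$-admissible field, a contradiction.

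\subsection*{Step 4: Flat presentations}
By part 2 of Lemma \ref{local} and by Lemma \ref{transfer}, it suffices to treat a core $E$ of weight $2$. Henselian fields with the same completion have the same Galois group and the same characters. By Ax--Sen--Tate, we may therefore assume that $E$ is algebraic over $\Q(F^\sharp)$. By Lemma \ref{basicC1}, we may assume that $E$ is not basic.

Then $p^\ell\notin\overline F^{\,\sharp}$. This follows from Lemma \ref{dich}, or is clear if the absolute value is trivial on $F$. Choose $u$ with $\phi(-u)\neq0$. Replacing it by $p^\ell u$ if necessary, we have $u\notin\overline F^{\,\sharp}$. Apply Proposition \ref{tiltop} with $L=E$ and its unique absolute value. The conclusion is absurd because $E$ is henselian. So some $E'=E(\xi,F')$ is alive.

If $F'=\overline F(z)$, then $E'$ is a core of weight $1$. Otherwise it is a core with respect to $F'$. Lift a non-trivial algebraic relation for $u$ to a polynomial $P\in W(F^\circ)[T]$. Since $z$ is transcendental over $F$, the element $P([z])\in W(F')$ is non-zero. A Teichm\"uller multiple of it lies in $\ker\theta$. So the absolute value is non-trivial on $F'$, and $E'$ is basic by Lemma \ref{dich}. In both cases $E'$ is $C_1$ at $\ell$. This proves Theorem \ref{drop}.\qed

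\subsection*{Step 5: Induction on the length of a symbol}
\begin{thm}\label{mod l}
Let $K$ be $n$-admissible, $i\geq1$ and $i+q\geq n$. For every hypersurface $Z\subseteq\PP^r_K$ of degree $\delta$ with $\delta^i\leq r$, we have $\KK_q(K)=\Nm_q(Z/K)+\ell\,\KK_q(K)$.
\end{thm}
\begin{proof}
Over a field that is $C_i$ at $\ell$, the hypersurface has a point of degree prime to $\ell$, and the equality holds for every $q$. By Theorem \ref{C0}, we may therefore assume that $K$ has weight $n>i$. Then $q\geq1$, and we argue by induction on $q$.

If the equality fails, there is a homomorphism $\Phi:\KK_q(K)\to\Z/\ell$ that kills $\Nm_q(Z/K)$ and is non-zero on some $\{\beta,u\}$, with $\beta\in\KK_{q-1}(K)$. By Theorem \ref{drop}, the character $\phi=\Phi(\{\beta,\cdot\})$ survives in a field that is $(n-1)$-admissible or $C_1$ at $\ell$. By the induction hypothesis or the first paragraph, this field has a finite subextension $L$ with
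\[
\beta_L\in\Nm_{q-1}(Z_L/L)+\ell\,\KK_{q-1}(L).
\]
For every $a\in L^\times$, the projection formula then gives
\[
\{\beta,\Nm_{L/K}a\}=\Nm_{L/K}\{\beta_L,a\}\in\Nm_q(Z/K)+\ell\,\KK_q(K).
\]
So $\phi_L=0$, a contradiction.
\end{proof}

\subsection*{Application to Kato-Kuzumaki's conjecture}
\begin{proof}[Proof of Theorem \ref{B}]
Put $n=2+\sum n_j$. We first show, by induction on the length of the tower, that every countable subset $X$ of $K^{(\ell)}$ lies in an $n$-admissible subfield.
\begin{itemize}
\item If $K$ is $p$-adic, take the relative algebraic closure of $\Q(X)$. Its residue field is an infinite algebraic extension of $\FF_p$, hence PAC. So it is a core.
\item If $K$ is finitely generated over $K'$, fix a transcendence basis. The set $X$ is algebraic over the field generated by this basis and a countable subset of $K'$. That subset lies in an admissible subfield of $K'^{(\ell)}\subseteq K^{(\ell)}$ of the required weight.
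\item If $K=K'\lau{t}$, we can take for $K^{(\ell)}$ the field generated by $K$, $K'^{(\ell)}$ and compatible roots $t^{1/a}$ with $\ell\nmid a$. The coefficients of the series in $X$ lie in an $(n-1)$-admissible field $\lambda\subseteq K'^{(\ell)}$. The henselisation of $\lambda(t,X)$ has residue field $\lambda$ and $b=1$.
\end{itemize}

Let $i\geq1$ and $i+q\geq n$. Let $Z\subseteq\PP^r_K$ be a hypersurface of degree $\delta$ with $\delta^i\leq r$, and let $\alpha\in\KK_q(K)$. Apply Theorem \ref{mod l} to an $n$-admissible subfield of $K^{(\ell)}$ over which both are defined. The resulting relation holds over a finite extension of $K$ of degree prime to $\ell$. Taking norms gives $\alpha\in\Nm_q(Z/K)+\ell\,\KK_q(K)$.

Since $\ell$ is arbitrary, the group $\KK_q(K)/\Nm_q(Z/K)$ is divisible. It is killed by $\delta$, so it is trivial. Finite extensions of $K$ are fields of the same kind, with the same $n$. So $K$ is $C_i^q$. The usual bounds give $\mathrm{cd}(K)\leq n$ \cite[II.4]{Ser}, which settles the case $i=0$.

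For the converse, note that every finite extension of $K$ has a symbol of length $n$ that is non-zero modulo $2$. For a $p$-adic field, this follows from the Hilbert symbol. It propagates along the tower by the surjectivity of residue maps, since a finite extension of $K_{j+1}$ has a valuation with group $\Z^{n_j}$, ordered lexicographically, and residue field finite over $K_j$. In particular $\mathrm{cd}(K)=n$.

If $i+q<n$, choose $\{a_0,\dots,a_{i+q}\}$ non-zero modulo $2$. Let $Z\subseteq\PP^{2^{i+1}-1}$ be the quadric of the Pfister form $\langle\!\langle a_0,\dots,a_i\rangle\!\rangle$. The symbol $\{a_0,\dots,a_i\}$ vanishes modulo $2$ over every field where $Z$ has a point. By the projection formula, $\{a_{i+1},\dots,a_{i+q}\}\notin\Nm_q(Z/K)$. As $2^i\leq2^{i+1}-1$, the field $K$ is not $C_i^q$.
\end{proof}

\end{document}
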